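# Soergel's conjecture for real reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Soergel's conjecture: Harish-Chandra modules with a given generalized infinitesimal character are the nilpotent modules over the Ext algebra of the equivariant intersection complexes on the Adams–Barbasch–Vogan space of Langlands parameters. The real form and the infinitesimal character are arbitrary. On simple objects the equivalence is the local Langlands correspondence.

## 1. Introduction

Let $G$ be a connected complex reductive group with an inner class of real forms and a Whittaker datum. Let $\chi$ be an infinitesimal character. Adams, Barbasch and Vogan [ABV] attach to these data a variety $X(\chi)$ on which the dual group $G^\vee$ has finitely many orbits.

Fix a finite cover $\tilde G^\vee$ of $G^\vee$. A *parameter* is a pair $\gamma=(O,\mathcal L)$, where $O$ is an orbit and $\mathcal L$ is an irreducible $\tilde G^\vee$-equivariant local system on $O$. The local Langlands correspondence [ABV, Theorems 1.18 and 10.11] is a bijection $\gamma\mapsto L_\gamma$ onto the irreducible Harish-Chandra modules with infinitesimal character $\chi$ of a family of strong real forms $G_\xi(\mathbb R)$. The trivial cover gives the pure inner forms, and every real form in the inner class occurs for some cover.

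Let $E_\gamma=\mathrm{IC}(O,\mathcal L)$, with complex coefficients, and put
$$A=\mathrm{Ext}^\bullet_{\tilde G^\vee}\Big(\bigoplus_\gamma E_\gamma,\bigoplus_\gamma E_\gamma\Big).$$
Write $\mathrm{nil}\text{-}A$ for the finite-dimensional right $A$-modules killed by all elements of large degree. Write $\mathcal M_\chi$ for the Harish-Chandra modules of finite length with generalized infinitesimal character $\chi$.

**Theorem.** *For every $G$, inner class, cover and $\chi$, there is an equivalence*
$$\bigoplus_\xi\mathcal M_\chi\big(G_\xi(\mathbb R)\big)\;\simeq\;\mathrm{nil}\text{-}A .$$
*It sends $L_\gamma$ to the one-dimensional module on which the projector onto $E_\gamma$ acts by $1$. For regular $\chi$ it is an equivalence of module categories over Soergel bimodules, acting by projective functors on one side and by convolution on the other.*

**Previous results.** This is the conjecture of Soergel [S3], who verified it for tori, for $SL_2(\mathbb R)$ and for complex groups, building on [S1, BGS]. Its shadow on Grothendieck groups is Vogan duality [Vo, ABV]. The best previous result is due to Bezrukavnikov and Vilonen [BV], who treat quasi-split semisimple groups at regular integral infinitesimal character. Ionov and Yun [IY] reproved that case geometrically and left the other real forms open. The theorem removes all of these hypotheses.

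Soergel, Virk and Wendt [SVW] constructed the graded geometric side of the conjecture. Their tilting theorem identifies equivariant mixed Tate motives on $X(\chi)$, with a square root of the Tate twist adjoined, with bounded complexes of graded projective $A$-modules. The theorem turns this identification into the Koszul duality with real groups that they were aiming at.

**Method.** The proofs in [BV, IY] use a Soergel functor built from generic representations, which exist only for quasi-split groups. We instead view both sides as modules over Soergel bimodules, generated by cuspidal objects, and show that their Hom spaces are assembled from the same parabolic Verma modules. We then compare them as lattices in codimension one, as in [S1, AJS, F, IY]. The generic semisimplicity in Lemma 3.2 is akin to that in [LW]. A 2-cocycle remains. We show that it vanishes using Knapp's argument on the structure of $R$-groups [Kn] and a multiplicity-one statement. No classification of real forms is used.

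## 2. Known results used

Until §9, $\chi$ is regular. Represent it by $\lambda\in V=\mathfrak h^*$. Let $\mathsf G$ be the identity component of the centralizer of $\exp(2\pi i\lambda)$ in $G^\vee$. Its Cartan subalgebra is $V$. Its roots $\Phi$ are the coroots of $G$ that are integral on $\lambda$, and $\Phi^+$ consists of those positive on $\lambda$. Let $W$ be its Weyl group and $X$ its flag variety.

Let $R$ be the completed local ring of $V$ at $0$. Let $\mathbb S$ be the rigid monoidal category of completed, ungraded Soergel bimodules for $(W,V)$. Its indecomposable objects are the $B_w$, $w\in W$, and its unit is $B_e=R$. The dual of $B$ is $B^*$. All actions of $\mathbb S$ are written on the right.

### 2.1. The dual side

By [ABV, Chapter 6], the stack $X(\chi)/\tilde G^\vee$ is a finite disjoint union of stacks $X/\mathsf K$. Here $\vartheta$ is an involution of $\mathsf G$ and $\mathsf K$ is the preimage of $\mathsf G^\vartheta$ in $\tilde G^\vee$.

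Let $\mathcal E$ be the category of semisimple equivariant complexes, with $\prod_k\mathrm{Ext}^k$ as morphisms. It is Krull–Schmidt, with indecomposable objects $E_\gamma$. The category $\mathbb S$ acts on it by convolution [S3, SVW].

Every Borel subgroup $\mathsf B$ contains a $\vartheta$-stable maximal torus $\mathsf T$. The stabilizer of $\mathsf B$ in $\mathsf K$ is the semidirect product of the preimage of $\mathsf T^\vartheta$, which is abelian, with a unipotent group. The latter permutes the choices of $\mathsf T$ transitively. So a parameter $\gamma$ is represented by a triple $(\mathsf T,\mathsf B,\tau)$, where $\tau$ is a character of the component group of the stabilizer.

The pair $(\mathsf T,\mathsf B)$ gives an involution $\vartheta_\gamma$ of $V$. The words *real*, *complex* and *(non)compact imaginary* refer to $\mathsf G$ and $\vartheta$, unless $G$ is mentioned. Put $d(\gamma)=\dim O$. Write $\gamma\xrightarrow{s}\delta$ if $E_\delta$ is a summand of $E_\gamma B_s$ and $d(\delta)=d(\gamma)+1$. We use the following facts from [LV]; see also [ABV, Chapter 17].

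**(L1)** Call a simple reflection $s$ a *descent* of $\gamma$ if $\alpha_s$ is complex with $\vartheta_\gamma\alpha_s<0$, or compact imaginary, or real with $\tau(\alpha_s^\vee(-1))=1$. The last equation is the *parity condition*. We have $E_\gamma B_s\cong E_\gamma^{\oplus2}$ exactly when $s$ is a descent.

**(L2)** The connected components of the graph of $s$-arrows that have more than one vertex are
$$\gamma\to\gamma\times s\ \ (\text{complex}),\qquad \gamma\to\delta\leftarrow\gamma\times s\ \ (\text{type I}),\qquad \delta\leftarrow\gamma\to\delta\times s\ \ (\text{type II}).$$
In the first case $s$ is called a *complex ascent* of $\gamma$, and it is a complex descent of $\gamma\times s$. The sources in types I and II are the parameters for which $s$ is noncompact imaginary. The targets are those for which $s$ is real and satisfies the parity condition. The two sources in type I lie on different orbits.

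**(L3)** The swaps in (L2), with all other parameters fixed, generate a right action of $W$, the *cross action*. It satisfies $\vartheta_{\gamma\times w}=w^{-1}\vartheta_\gamma w$. If $s$ is not real, then $(\mathsf T,\mathsf B,\tau)\times s=(\mathsf T,s\mathsf Bs^{-1},\tau)$.

### 2.2. The representation side

Translation by $\lambda$ identifies $R$ with the completion of $Z(\mathfrak g)$ at $\chi$. Consider the $(\mathfrak g,K)$-modules with a commuting action of $R$ that extends the action of $Z(\mathfrak g)$, and whose $K$-multiplicity spaces are finite over $R$. Let $\hat{\mathcal M}$ be the sum of these categories over all $\xi$.

By Harish-Chandra's finiteness theorem [Wa, §3.4], the module $R\otimes_{Z(\mathfrak g)}U(\mathfrak g)\otimes_{U(\mathfrak k)}F$ lies in $\hat{\mathcal M}$ for each finite-dimensional $K$-module $F$. It is projective. Hence each $L_\gamma$ has a projective cover $P_\gamma$, and $\hat{\mathcal M}$ is the category of finitely generated right modules over $\mathrm{End}(\bigoplus P_\gamma)$. Its objects of finite length form $\bigoplus_\xi\mathcal M_\chi$.

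Let $\mathcal P$ be the category of projective objects of $\hat{\mathcal M}$. We must construct an equivalence $\mathcal P\simeq\mathcal E$ with $P_\gamma\mapsto E_\gamma$.

The completed Harish-Chandra bimodules generated by the wall-crossing bimodules form a monoidal category equivalent to $\mathbb S$. See [S2], and [Vu, Theorems 1.1 and 1.2] for nonintegral $\lambda$. So $\mathbb S$ acts on $\hat{\mathcal M}$, on $\mathcal P$ and on deformed category $\mathcal O$.

### 2.3. Vogan duality

Let $\mathrm{St}_\gamma$ be the standard module with Langlands quotient $L_\gamma$. We use duality in the following form ([Vo]; [ABV, Theorem 1.24 and Chapters 15–17]).

**(V1)** The module $\mathrm{St}_\gamma$ is attached to a Cartan subgroup whose Cartan involution on $V$ is $\theta=-\vartheta_\gamma$. A real simple root fails the parity condition exactly when the corresponding imaginary root of $G$ is compact. The correspondence commutes with the cross actions.

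**(V2)** Up to sign, $[\mathrm{St}_\gamma:L_\delta]$ is the alternating sum of the multiplicities of $\mathcal L_\gamma$ in the cohomology sheaves of $E_\delta$.

**(V3)** The multiplicity of $P_\delta$ in $P_\gamma B_s$, which is $[L_\delta B_s:L_\gamma]$, equals the multiplicity of $E_\delta$ in $E_\gamma B_s$. Hence the same holds with any $B\in\mathbb S$ in place of $B_s$.

## 3. Cuspidal parameters

Call a parameter *cuspidal* if it is not the target of an arrow. By induction on $d$, every $E_\gamma$ is a summand of some $E_cB$ with $c$ cuspidal. By (V3), the same holds in $\mathcal P$.

Fix a cuspidal parameter $c=(O,\mathcal L)=(\mathsf T,\mathsf B,\tau)$, and let $I$ be its set of real simple roots. Let ${}^IW$ be the set of shortest representatives of $W_I\backslash W$. Put
$$V_0=V^{\vartheta_c},\qquad W_0=\{w\in W: w\vartheta_c=\vartheta_cw,\ w\Phi_I^+=\Phi_I^+\}\subset{}^IW .$$

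**Lemma 3.1.**

(a) *The involution $\vartheta_c$ is $-1$ on $\Phi_I$ and preserves $\Phi^+\setminus\Phi_I$. The parabolic $\mathsf P\supset\mathsf B$ of type $I$ is $\vartheta$-stable and is generated by $\mathsf B$ and $\vartheta\mathsf B$. The closure of $O$ is the preimage of the closed orbit $\mathsf K\cdot\mathsf P$.*

(b) *$E_c$ is clean: up to shift it equals both $j_!\mathcal L$ and $j_*\mathcal L$, where $j:O\hookrightarrow X$. Also $E_cB_s=0$ for $s\in I$.*

(c) *$L_c$ is attached to a maximally split Cartan subgroup. It occurs in no standard module other than $\mathrm{St}_c$.*

(d) *$W_0$ acts faithfully on $V_0$ as a reflection group. Its reflecting hyperplanes are the kernels of the roots outside $\Phi_I$.*

(e) *Let $x\in{}^IW$. Then $c\times x=(\mathsf T,x\mathsf Bx^{-1},\tau)$, and this is cuspidal if $x\in W_0$. If $x^{-1}\vartheta_cx$ is the involution of some cuspidal parameter, then $x\in W_0$.*

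*Proof.* (a) There are no complex descents, so $\vartheta_c$ sends each simple root outside $I$ into $\Phi^+\setminus\Phi_I$. This gives the first two sentences. The orbit of a $\vartheta$-stable parabolic is closed. In its Levi quotient, the Borel subgroups opposite to their $\vartheta$-images form the open orbit.

(b) This is the argument of [LV]. Let $p_s$ be the $\mathbb P^1$-fibration of $X$ of type $s\in I$. The local system $\mathcal L$ has monodromy $-1$ on the fibres $\mathbb C^\times$ of $p_s|_O$. So $p_{s*}$ kills $j_!\mathcal L$, $j_*\mathcal L$ and the cone $\mathcal K$ of the map between them.

Suppose $\mathcal K\ne0$, and take an orbit $O_1$ of maximal dimension in its support. Since $\overline{O_1}\ne\overline O$, it is not $p_s$-saturated for some $s\in I$. The fibre through a point of $O_1$ then meets the support in a nonempty finite set. This gives $p_{s*}\mathcal K\ne0$, a contradiction.

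(c) Imaginary roots of $G$ are integral, so they correspond to $\Phi_I$. By (V1) they are all compact. The second assertion follows from (b) and (V2).

(d) Let $\alpha\notin\Phi_I$ and $\alpha'=\vartheta_c\alpha$. Suppose that $\alpha\ne\alpha'$ and that they form an acute angle. For the root $\beta=\alpha^\vee$ of $G$, the bracket $[X_\beta,\theta X_\beta]$ is then a noncompact imaginary root vector of $G$. This contradicts (c).

So $\alpha=\alpha'$, or $\alpha\perp\alpha'$, or $\alpha+\alpha'$ is a root. Accordingly $s_\alpha$, $s_\alpha s_{\alpha'}$ or $s_{\alpha+\alpha'}$ commutes with $\vartheta_c$ and acts on $V_0$ as the reflection in $\ker\alpha$. Multiplying by an element of $W_I$, which fixes $V_0$ pointwise, we move it into $W_0$. These reflections act transitively on the chambers of $V_0$. An element of $W_0$ that fixes the dominant chamber fixes $\Phi^+$, so it is trivial.

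(e) A reduced word for $x$ crosses no real root, so the formula follows from (L3). If $x\in W_0$, the involution, the simple real roots and their parity are unchanged.

Under the last hypothesis, $x\Phi^+\setminus\Phi_I$ is $\vartheta_c$-stable. If $v$ is positive on $x\Phi^+$, then $v+\vartheta_cv\in V_0$ is positive on $x\Phi^+\setminus\Phi_I$. By (d), $x\Phi^+=w\Phi^+$ for some $w\in W_0$. ∎

For $w\in W_0$ write $cw=c\times w$. For a simple reflection $n$ of $W_0$, let $t=t_n$ be a linear equation of its hyperplane in $V_0$, so that $n(t)=-t$. The roots vanishing on that hyperplane form a standard subsystem $\Phi_J$ with $J\supset I$. We have $W_J\cap W_0=\{e,n\}$.

### Parabolic Verma modules

Let $S$ be the completed local ring of $V_0$ at $0$, a quotient of $R$. Let $Q$ be its field of fractions. For $x\in{}^IW$ define a functor on $\mathbb S$ by
$$D_x(B)=S\otimes_R\mathrm{Hom}_{\mathbb S}(B_x,B)\,\big/\,\langle\text{maps through }B_y:\ y\notin{}^IW\text{ or }y\not\ge x\rangle .$$
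The tensor product uses the left action of $R$. The functor $D_x$ is generated by the class $h_x\in D_x(B_x)$ of the identity. It depends only on $W$, $V$, $I$ and $V_0$.

By Lemma 3.1(c), $\mathrm{St}_c=\mathrm{Ind}_{MA_0N}(\sigma\otimes\nu)$ for a minimal parabolic $MA_0N$ with $\mathrm{Re}\,\nu$ weakly dominant. Let $\mathfrak q=\mathfrak m+\mathfrak a+\mathfrak n$ be its complexified Lie algebra. Then $V_0=\mathfrak a^*$, and $\nu$ is the projection of $\lambda$ to $V_0$.

For $\alpha\in\Phi^+\setminus\Phi_I$ we have $2\alpha(\nu)=(\alpha+\vartheta_c\alpha)(\lambda)>0$. So these are exactly the integral coroots of $\mathfrak n$, and $\lambda$ is dominant for a Borel subalgebra of $\mathfrak q$.

For $x\in{}^IW$, let $\Delta_x$ be the $\mathfrak q$-parabolic Verma module of highest weight $x\lambda-\rho$, deformed over $S$. An element $a\in R$ of the centre acts on it by $x(a)|_{V_0}$.

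Let $\mathsf M$ be the Verma module of highest weight $\lambda-\rho$, deformed over $R$. The functor $B\mapsto\mathsf MB$ is an equivalence from $\mathbb S$ to the projective objects of its block in deformed category $\mathcal O$. The object $\mathsf MB_y$ covers the simple module of highest weight $y\lambda-\rho$ [BG, S1, F].

The locally $\mathfrak q$-finite $S$-modules in this block form a highest weight category over $S$ with standard objects $\Delta_x$. The largest quotient of $\mathsf MB$ in that category is $\Delta_eB$. So the functor $B\mapsto\Delta_eB$ is full. Its kernel is generated by $\ker(R\to S)$ and the $B_y$ with $y\notin{}^IW$.

**Lemma 3.2.**

(a) *$\Delta_eB$ has a functorial filtration with subquotients $D_x(B)\otimes_S\Delta_x$, increasing in an order that refines the Bruhat order. Each $D_x(B)$ is free over $S$, and $D_x(B_x)=S$. The right action of $a\in R$ on $D_x$ is the left action of $x(a)$.*

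(b) *$Q\otimes D_x$ is a simple $Q$-linear functor, with endomorphism ring $Q$.*

(c) *Tensor product of morphisms gives a split injection $D_e(B)\otimes_SD_e(B')\to D_e(BB')$.*

(d) *For $w,w'\in W_0$, the pairings $D_w(B)\times D_{w'}(B')\to Q\otimes D_{ww'}(BB')$ that are natural in $B$ and $B'$ form a $Q$-vector space of dimension at most one.*

*Proof.* (a) This is the canonical standard filtration of a projective object. Its $x$th multiplicity space is $\mathrm{Hom}(\Delta_eB_x,\Delta_eB)$ modulo the maps through earlier projectives, and this is $D_x(B)$.

(b) The pointwise stabilizer of $V_0$ in $W$ is $W_I$. So the $\Delta_x$ have distinct central characters, and over $Q$ the filtration splits canonically. By fullness, $Q\otimes\mathrm{Hom}(B,B')$ maps onto $\mathrm{Hom}_Q(Q\otimes D_x(B),Q\otimes D_x(B'))$.

(c) The inclusion $D_e(B)\otimes\Delta_e\subset\Delta_eB$ has a cokernel with a standard filtration. Apply $B'$, and then $\mathrm{Hom}(\Delta_e,-)$. Both functors are exact, and the resulting cokernel is free.

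(d) A pairing is determined by its value on $(h_w,h_{w'})$. Consider the action of $R$ between the two factors of $B_wB_{w'}$. The value is an eigenvector for this action, with character $a\mapsto w(a)|_{V_0}$. By the splitting in (b), the dimension of this eigenspace is the standard multiplicity $(\Delta_wB_{w'}:\Delta_{ww'})$.

The classes $[\Delta_x]$ form the standard basis of $\mathrm{sgn}\otimes_{W_I}\mathbb Z[W]$, on which $B_s$ acts by $1+s$. Left multiplication by $w$ permutes this basis and commutes with the right action. So the multiplicity equals $(\Delta_eB_{w'}:\Delta_{w'})=1$. ∎

## 4. Two properties shared by both sides

When we work in one of $\mathcal P$ and $\mathcal E$, we write $c$ for the object $P_c$ or $E_c$.

**Proposition 4.1.** *The following hold in $\mathcal P$ and in $\mathcal E$, for cuspidal $c$ and $c'$.*

**(H1)** *$\mathrm{End}(c)=S$. The functor $B\mapsto\mathrm{Hom}(c',cB)$ has a filtration whose subquotients are the $D_w$ with $w\in W_0$ and $cw=c'$. Each occurs once, in an order that refines the Bruhat order.*

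**(H2)** *Let $n$ be a simple reflection of $W_0$. There are morphisms $g:cn\to cB_n$ and $g':cB_n\to cn$ such that $g'g$ is a power of $t_n$, and $g\circ a=(n(a)\,\mathrm{id}_{B_n})\circ g$ for all $a\in S$.*

### Proof for $\mathcal P$

Make the $\Delta_x$ into $(\mathfrak g,M)$-modules, using $\sigma$ for $\Delta_e$ and shifting by the root lattice for the others. Let $\Pi$ be the Bernstein functor from $(\mathfrak g,M)$-modules to $(\mathfrak g,K)$-modules. We use three of its standard properties [KV, Chapters II, III, XI]:

- It commutes with tensoring by Harish-Chandra bimodules.
- It is exact on modules with a standard filtration, since these are $(\mathfrak k,M)$-projective.
- It takes parabolic Verma modules to principal series.

Thus $\Pi_x=\Pi(\Delta_x)$ is a principal series deformed over $S$, and its $K$-multiplicity spaces are free over $S$. Its special fibre has the same character as $\mathrm{St}_{c\times x}$. For $x=e$ the special fibre is $\mathrm{St}_c$.

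We claim that $\Pi_e=P_c$. Let $\mathcal V\in\hat{\mathcal M}$ have finite length, with contragredient $\mathcal V^\vee$. Frobenius reciprocity gives
$$\mathrm{Hom}(\Pi_e,\mathcal V)=\mathrm{Hom}_{\mathfrak g,M}\big(\Delta_e,\mathcal J(\mathcal V^\vee)\big).$$
Here $\mathcal J$ is the Jacquet functor, which takes the vectors of the algebraic dual that are killed by a power of $\mathfrak n$. It is exact [Wa, §4.1].

Since $\lambda$ is dominant, every vector of generalized weight $\lambda-\rho$ in $\mathcal J(\mathcal V^\vee)$ is a highest weight vector. So the right side is a functorial direct summand of a generalized weight space, and it is exact in $\mathcal V$. Hence the projective cover of $\Pi_e$ splits modulo every power of the maximal ideal of $R$, and $\Pi_e$ is projective. Its only simple quotient is $L_c$, which proves the claim.

The module $\mathrm{Hom}(P_{c'},\Pi_x)$ is a direct summand of some $\mathrm{Hom}_K(F,\Pi_x)$. So it is free over $S$, of rank $[\mathrm{St}_{c\times x}:L_{c'}]$. By Lemma 3.1(c),(e), this rank is $1$ if $x\in W_0$ and $cx=c'$, and it is $0$ otherwise. Applying $\mathrm{Hom}(P_{c'},\Pi(-))$ to the filtration of Lemma 3.2(a) gives (H1).

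We turn to (H2). The standard factors $\Delta_x$ of $\Delta_eB_n$ have $x\in W_J$. On a linear form, the central characters of two of them differ by a multiple of $t$, and this multiple is nonzero for some linear form. So the quotient map $\Delta_eB_n\to\Delta_n$ splits after inverting $t$. We obtain $S$-linear maps $\Pi_n\to cB_n\to\Pi_n$ whose composite is a power of $t$.

It remains to show that $\Pi_n\cong P_{cn}$ after inverting $t$. These two modules are induced from the same deformed data, through unipotent radicals $N$ and $N'$. The integral coroots of $N'$ are $n(\Phi^+\setminus\Phi_I)$. So every integral coroot separating $N$ from $N'$ lies in $\Phi_J$.

Join $N$ to $N'$ by a minimal gallery. Consider a wall of this gallery, with equation $z$. The intertwining operator across it is induced from a Levi subgroup of real rank one. It is meromorphic in $z$ and invertible over $\mathbb C((z))$ [KS].

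If $z$ is not proportional to $t$, that Levi subgroup has no integral root that is real or complex. Its principal series at $z=0$ are then irreducible [SV, Theorem 1.1]. So the operator, rescaled by a power of $z$, is an isomorphism over $\mathbb C[[z]]$. Composing the operators proves (H2).

### Proof for $\mathcal E$

We work with graded Ext groups and complete at the end. Cleanness gives $\mathrm{Ext}^\bullet(c,c)=H^\bullet_{\mathsf K}(O)=\mathbb C[V_0]$.

Let $c'=(O',\mathcal L')$ have real simple roots $I'$. Let $\nabla_w$ be the $*$-extension of the constant sheaf on the Schubert cell $w$. By cleanness and base change, $\mathrm{Ext}^\bullet(c',c*\nabla_w)$ is the equivariant Borel–Moore homology of
$$Z_w=\{(\mathsf B,\mathsf B')\in O\times O'\text{ in relative position }w\}$$
with coefficients in $\mathcal L\boxtimes\mathcal L'^{-1}$. By Lemma 3.1(b) this group depends, up to shift, only on $W_IwW_{I'}$. Take $w$ minimal in this double coset.

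Suppose $(\mathsf B,\mathsf B')\in Z_w$, with parabolics $\mathsf P,\mathsf P'$ of types $I,I'$. Minimality of $w$ gives $\mathsf B\subset(\mathsf P\cap\mathsf P')\,\mathrm{Rad}_u\mathsf P$. This group is $\vartheta$-stable, so it equals $\mathsf P$ by Lemma 3.1(a). The same holds with the roles reversed.

Hence $\mathsf P$ and $\mathsf P'$ have a common Levi subgroup, and $\mathsf B\cap\mathsf B'$ is a Borel subgroup of the $\vartheta$-stable group $\mathsf P\cap\mathsf P'$. It therefore contains a $\vartheta$-stable maximal torus $\mathsf T$. So $\vartheta_{c'}=w^{-1}\vartheta_cw$, and $w\in W_0$ by Lemma 3.1(e). Since $(\mathsf T,\mathsf B)$ determines $\mathsf B'$, the variety $Z_w$ is a single orbit. Consequently
$$\mathrm{Ext}^\bullet(c',c*\nabla_w)\cong\begin{cases}\mathbb C[V_0]&\text{if }w\in W_0\text{ and }cw=c',\\0&\text{otherwise.}\end{cases}$$

Now filter $B\in\mathbb S$ by the double cosets $\Omega$. Let $j_\Omega$ be the inclusion of the corresponding union of cells, and put
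$$F_\Omega(B)=\mathrm{Ext}^\bullet(c',c*j_{\Omega*}j_\Omega^!B).$$
This vanishes unless $\Omega=wW_I$ with $w\in W_0$ and $cw=c'$.

In that case the stratum $\Omega$ is the attracting set of a fixed component, for a central cocharacter of the standard Levi subgroup of type $I$. The complex $j_\Omega^!B$ is pulled back from that component. So it is semisimple, by purity of hyperbolic restriction [Br]. Thus $j_{\Omega*}j_\Omega^!B$ is a direct sum of shifts of objects $\nabla_w*B_z$ with $z\in W_I$. Only $z=e$ contributes, because $c'B_z^*=0$ otherwise.

So $F_\Omega(B)$ is free over $\mathbb C[V_0]$, and its left and right actions differ by $w$. Different $w$ act differently on $V_0$. Hence all connecting maps vanish, and the $F_\Omega$ are the subquotients of a filtration of $\mathrm{Ext}^\bullet(c',cB)$.

A summand with $z=e$ is given by a class in the costalk of $B$ along the cell $w$. By parity vanishing, this class lifts to a morphism $B_w\to B$. So $F_\Omega$ is generated by $F_\Omega(B_w)\cong\mathbb C[V_0]$. It vanishes on $B_y$ for $y\not\ge w$, by support, and for $y\notin{}^IW$, because then $cB_y=0$. Its completion is therefore a quotient of $D_w$, and it equals $D_w$ by Lemma 3.2(a),(b). This proves (H1).

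For (H2), put $c'=cn$ and $\mathcal F=cB_n$. Let $i:Y\hookrightarrow X$ be the closed set of Borel subgroups whose parabolic of type $I$ is $\vartheta$-stable. The support of $c'$ is open and closed in $Y$.

The parabolic of type $J$ over a point of $O$ is $\vartheta$-stable. So the involution $\vartheta_1$ of any orbit $O_1$ in the support of $\mathcal F$ lies in $W_J\vartheta_c$, and it fixes the hyperplane $\ker t\subset V_0$ pointwise. If it fixes all of $V_0$, then $O_1\subset Y$. Otherwise some linear form on $V$ vanishes on $V^{\vartheta_1}$ and restricts to $t$ on $V_0$. This form is zero in $H^2_{\mathsf K}(O_1)$.

A product $a$ of such forms kills $\mathcal F|_{X\setminus Y}$. So multiplication by $a$ factors as $\mathcal F\to i_*i^!\mathcal F\to\mathcal F$, and $a|_{V_0}=t^k$ for some $k$.

By cleanness, $i^!\mathcal F=\mathcal F_1\oplus\mathcal F_2$, where $\mathcal F_1$ is an iterated extension of shifts of $c'$ and $\mathrm{Ext}^\bullet(c',\mathcal F_2)=0$. The module $\mathrm{Ext}^\bullet(c',\mathcal F_1)=\mathrm{Ext}^\bullet(c',\mathcal F)$ is free by (H1). So $\mathcal F_1$ is a direct sum of shifts of $c'$. It follows that $t^k$ times any $\mathrm{End}(c')$-linear functional on $\mathrm{Hom}(c',\mathcal F)$ is composition with a morphism $g':\mathcal F\to c'$.

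Apply this to the projection onto $D_n(B_n)\cong S$. Let $f$ lift $h_n$, and put $g=\frac12\big((t\,\mathrm{id}_{B_n})\circ f-f\circ t\big)$. Only $D_e$ and $D_n$ can contribute to $\mathrm{Hom}(c',\mathcal F)$, so $g$ satisfies the commutation rule in (H2). Also $g'g=\pm t^{k+1}$. ∎

By (H1), both $\mathcal P$ and $\mathcal E$ are direct sums indexed by the sets $\Gamma_0=cW_0$. The summand for $\Gamma_0$ is generated under $\mathbb S$ by the objects in $\Gamma_0$. By (V3) it involves the same set $\Gamma$ of parameters on both sides. We fix $\Gamma_0$ and restrict to these summands.

## 5. Comparison over the field of fractions

Work in either category. Put $C=\bigoplus_{c\in\Gamma_0}c$ and $\mathbf S=\mathrm{End}(C)=S^{\Gamma_0}$, with idempotents $1_c$. Put $\mathbf Q=Q^{\Gamma_0}$. The group $W_0$ acts on these rings by $(wa)_c=w(a_{cw})$. Define
$$H(B)=\mathrm{Hom}(C,CB),\qquad fg=(f\,\mathrm{id}_{B'})\circ g\in H(BB')\quad\text{for }f\in H(B),\ g\in H(B').$$
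This product is associative, and $H(R)=\mathbf S$. For subfunctors $F_1,F_2$, let $F_1F_2$ be the subfunctor generated by products of their elements.

Adjunction gives $\mathrm{Hom}(CB,CB')=H(B'B^*)$. Under this identification, composition and the action of $\mathbb S$ are expressed by the product and by morphisms of $\mathbb S$. So the functor $H$ with its product determines the $\mathbb S$-module category, up to idempotent completion.

By (H1),
$$\mathbf Q\otimes_{\mathbf S}H=\bigoplus_{w\in W_0}H_w,\qquad 1_cH_w\cong Q\otimes D_w,$$
where $fa=w(a)f$ for $f\in H_w$ and $a\in\mathbf S$. We say that the elements of $H_w$, and the corresponding morphisms $CB\to CB'$, have *degree* $w$. Degrees multiply. For $\Omega\subset W_0$ put
$$H^\Omega=H\cap\bigoplus_{w\in\Omega}H_w,\qquad H^w=H^{\{w\}}.$$
Then $1_cH^e=D_e$ canonically. So the morphisms $cB\to cB'$ of degree $e$ are exactly those coming from $\mathbb S$.

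In (H2), the element $g'\in H(B_n^*)$ has components of degrees $e$ and $n$ only. The first contributes nothing to $g'g$, because $H(R)$ has degree $e$. Replacing $g'$ by $\frac12(tg'-g't)$, we find that for some $k$
$$t_n^k\in(H^nH^n)(R).\tag{5.1}$$
Hence $H_wH_n=H_{wn}$, and by induction $H_wH_{w'}=H_{ww'}$.

From now on $H$ refers to $\mathcal P$ and $H'$ to $\mathcal E$. A *lift* of $w$ is a left $\mathbf Q$-linear isomorphism of functors $H_w\to H'_w$. By Lemma 3.2(b), the lifts of $w$ form a $\mathbf Q^\times$-torsor.

Let $\phi$ and $\phi'$ be lifts of $w$ and $w'$. The products on both sides are nonzero on each component. So by Lemma 3.2(d) there is a unique lift $\phi\phi'$ of $ww'$ with
$$(\phi\phi')(fg)=\phi(f)\,\phi'(g).$$
This law is associative, because triple products generate. Its unit $1$ is the canonical identification of $H_e$ with $H'_e$.

The lifts therefore form a group, which is an extension of $W_0$ by $\mathbf Q^\times$. A homomorphic section gives a multiplicative isomorphism $\mathbf Q\otimes H\to\mathbf Q\otimes H'$. We will find a section that carries $H$ onto $H'$.

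## 6. Rank one

Fix a simple reflection $n$ of $W_0$, with its $t$ and $J$. Call a pair $(c,n)$ *split* on one side if $1_cH^{\{e,n\}}=1_cH^e\oplus1_cH^n$ on that side. Otherwise call it *glued*. If $cn\ne c$, the pair is automatically split.

Choose a reduced word for $n$ in $W$, and apply it to $c$ by the cross action. A complex ascent increases the number of positive roots that the involution sends to negative roots. Since $\vartheta_{cn}=\vartheta_c$, some step is not a complex ascent.

Let $s$ be the first such step and let $x$ be the product of the earlier steps. Put $y=y_n=xs\in{}^IW\cap W_J$. These elements depend only on $\vartheta_c$, so they are the same for all $c\in\Gamma_0$. Put $\gamma=c\times x$. Since $x\alpha_s\notin\Phi_I$, the reflection $s$ is not real for $\gamma$.

**Lemma 6.1.** *Suppose that $(c,n)$ is split on one side. Then:*

(a) *$s$ is noncompact imaginary for $\gamma$, and $n=xsx^{-1}$.*

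(b) *On that side there is an isomorphism $(cn)B_y\to cB_y$ of degree $n$.*

(c) *If $cn=c$, then $cB_y$ is the sum of two nonisomorphic indecomposable objects.*

*Proof.* The ring $\mathrm{End}(cB_x\oplus cB_y)$ is graded by $\{e,n\}$. Its part of degree $e$ is a quotient of $\mathrm{End}(B_x\oplus B_y)$, whose simple modules are one-dimensional. Every simple module of a $\mathbb Z/2$-graded ring of this kind is a quotient of a graded-simple module. The two components of a graded-simple module are simple or zero over the part of degree $e$. So every indecomposable summand of $cB_x\oplus cB_y$ has multiplicity at most $2$.

Summands of $cB_z$ have $d\le d(c)+\ell(z)$. Since $d(\gamma)=d(c)+\ell(x)$, the object $\gamma$ occurs in $cB_x$. Also $B_xB_s$ is the sum of $B_y$ and of objects $B_z$ with $z<x$. If $s$ were a descent of $\gamma$, then by (L1) the object $\gamma$ would occur twice in $cB_y$, hence at least three times in all. So $s$ is noncompact imaginary. The reflection in the imaginary root $x\alpha_s$ lies in $W_0\cap W_J$, so it is $n$. This proves (a), and shows that $\gamma\times s=(cn)\times x$.

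If $cn\ne c$, we are in type I, so $cB_y$ and $(cn)B_y$ have a common summand. Both objects are indecomposable, since their endomorphism rings are quotients of $\mathrm{End}(B_y)$. So they are isomorphic. Every morphism between them has degree $n$.

If $cn=c$, we are in type II, so $cB_y$ has two nonisomorphic summands. Write $\Lambda=\mathrm{End}(cB_y)=\Lambda^e\oplus\Lambda^n$, where $\Lambda^e$ is local. If $\Lambda^n$ contained no unit, $\Lambda$ would be local. So it contains a unit. Then $\Lambda/\mathrm{rad}\,\Lambda$ has dimension at most $2$. This proves (b) and (c). ∎

**Proposition 6.2.** *A pair $(c,n)$ is split in $\mathcal P$ if and only if it is split in $\mathcal E$. There is a lift $\psi_n$ of $n$ with $\psi_n^2=1$ such that $1\oplus\psi_n$ carries $H^{\{e,n\}}$ onto $H'^{\{e,n\}}$.*

*Suppose $(c,n)$ is glued and $u\in\mathbf S^\times$. Then $1\oplus u\psi_n$ has this property, after localizing at the prime $(t)$ of the $c$-component, if and only if $u_c\equiv1\pmod t$.*

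*Proof.* On either side, the projection of $1_cH^{\{e,n\}}$ to degree $n$ is a copy of $D_n$. Indeed, it is contained in the subquotient $D_n$ of (H1). It contains the generator $h_n$, because $H(B_n)$ has only degrees $e$ and $n$.

Multiplication therefore gives a pairing $\mu:D_n\times D_n\to Q\otimes D_e$. Call a pairing *primitive* if its values lie in $D_e$ but do not all lie in $pD_e$ for any prime element $p$ of $S$. By Lemma 3.2(d), two primitive pairings differ by a unit.

*In the split case, $\mu$ is primitive.* Its values lie in $D_e$. If they all lay in $pD_e$, then by Lemma 6.1(b) the identity of $cB_y$ would be divisible by $p$.

*In the glued case, $t^2\mu$ is primitive.* Let $f=f_e+f_n\in1_cH^{\{e,n\}}$. Then $tf+ft=2tf_e$, so $tf_e\in D_e$. Hence $f_n\mapsto tf_e$ defines a natural map $\eta:D_n\to D_e/tD_e$, and
$$1_cH^{\{e,n\}}=\{f_e+f_n:\ f_n\in D_n,\ tf_e\in D_e,\ tf_e\equiv\eta(f_n)\}.\tag{6.1}$$
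The pair is glued exactly when $\eta\neq0$. Taking the component of degree $e$ of a product shows that $t^2\mu$ has values in $D_e$ and that
$$t^2\mu(b,b')\equiv-\eta(b)\eta(b')\pmod t.\tag{6.2}$$
By Lemma 3.2(c), the right side is not identically zero. By (5.1), no prime other than $t$ divides $t^2\mu$. So $t^2\mu$ is primitive.

We will use the following normalization. Suppose $\phi$ is a lift of $n$ and $\phi^2=u$ is a unit on the components $c$ and $cn$. Then $n(u)=u$, because $u$ commutes with $\phi$. So there is a unit $v$ with $v\,n(v)=u^{-1}$ on these components. This is clear if $cn\ne c$, and if $cn=c$ we take a square root. Then $(v\phi)^2=1$ on these components.

*The two sides have the same type.* Suppose the pair is split for $H$ and glued for $H'$. The opposite case is symmetric. Take $\phi$ carrying $D_n$ onto $tD_n$. By primitivity $\phi^2$ is a unit, so we may assume $\phi^2=1$.

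Then $1\oplus\phi$ gives an injective ring map from $\Lambda=\mathrm{End}(P_cB_y)$ to $\Lambda'=\mathrm{End}(E_cB_y)$. Since $tf_n=tf-tf_e$, its image lies in $\Lambda'^e+t\Lambda'$. By Lemma 6.1(c) and (V3), $\Lambda'/\mathrm{rad}\,\Lambda'=\mathbb C\times\mathbb C$. In this quotient the local ring $\Lambda'^e$ maps to the scalars, and $t$ maps to zero. So all of $\Lambda$ maps to the scalars. This is impossible, because $\Lambda$ has a nontrivial idempotent.

*Construction of $\psi_n$.* Take $\phi$ carrying $D_n$ onto $D_n$, normalized so that $\phi^2=1$. On split components we are done. On a glued component, identify the two copies of $D_n$ by $\phi$, so that $\mu=\mu'$. By (6.2) and Lemma 3.2(c),
$$\eta(h_n)\otimes\eta(h_n)=\eta'(h_n)\otimes\eta'(h_n)$$
in the tensor square of a free module over the domain $S/t$. Hence $\eta'=\pm\eta$. Changing the sign of $\phi$ on this component if necessary, we get $\eta'=\eta$. Both remaining assertions now follow from (6.1). ∎

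## 7. Gluing the rank-one isomorphisms

Let $\mathfrak p$ be a prime of $\mathbf S$ of height one, and put $H^\Omega_{\mathfrak p}=\mathbf S_{\mathfrak p}\otimes_{\mathbf S}H^\Omega$. A family of lifts $\phi=(\phi_w)_{w\in\Omega}$ is *good at $\mathfrak p$* if it carries $H^\Omega_{\mathfrak p}$ onto $H'^\Omega_{\mathfrak p}$. Multiplying the whole family by one unit, on the left or on the right, preserves goodness.

**Lemma 7.1.** *Let $\phi$ be good at $\mathfrak p$, and let $n$ be simple.*

(a) *If $w(t_n)\notin\mathfrak p$ for all $w\in\Omega$, then $\phi\psi_n$ is good at $\mathfrak p$.*

(b) *If $t_n\notin\mathfrak p$, then $\psi_n\phi$ is good at $n(\mathfrak p)$.*

*Proof.* By (5.1),
$$H^{\Omega n}t^k\subset H^{\Omega n}H^nH^n\subset H^\Omega H^n\subset H^{\Omega n}.$$
In (a), right multiplication by $t$ on $H^{\Omega n}_{\mathfrak p}$ has the units $-w(t)$ as its eigenvalues, so it is invertible. Hence $H_{\mathfrak p}^{\Omega n}=H_{\mathfrak p}^\Omega H^n$. In (b) we get $H^{n\Omega}_{n(\mathfrak p)}=H^nH^\Omega_{\mathfrak p}$ in the same way. These identities also hold for $H'$, and $\psi_n(H^n)=H'^n$. ∎

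Call a single lift *integral* if it is good at every $\mathfrak p$.

**Lemma 7.2.** *The integral lifts form a group $\tilde W$, which is an extension of $W_0$ by $\mathbf S^\times$. It is generated by $\mathbf S^\times$ and the $\psi_n$.*

*Proof.* Let $n_1\cdots n_k$ be a reduced word in $W_0$. The linear forms $n_1\cdots n_{j-1}(t_{n_j})$ are pairwise nonproportional. So at most one of them lies in a given $\mathfrak p$. Start with the corresponding factor $\psi_{n_j}$, or with $\psi_{n_1}$ if there is none. Apply Lemma 7.1(a) to the later factors and Lemma 7.1(b) to the earlier ones. This shows that $\psi_{n_1}\cdots\psi_{n_k}$ is good at $\mathfrak p$.

Two integral lifts of the same element differ by a unit. So the integral lifts of $w$ are the unit multiples of such a product, for any reduced word for $w$. Since $\psi_n^2=1$, the set of integral lifts is stable under multiplication by each $\psi_n$. ∎

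A *mirror* is a pair $(c,r)$, where $r$ is a reflection in $W_0$ and $cr=c$. It defines a prime $\mathfrak p(c,r)$, given by the hyperplane of $r$ in the $c$-component. An integral lift $\phi$ of $r$ is *admissible* for $(c,r)$ if the family $(1,\phi)$ is good at $\mathfrak p(c,r)$.

**Lemma 7.3.** *Conjugation by an integral lift of $w$ carries the admissible lifts for $(c,r)$ to those for $(cw^{-1},wrw^{-1})$. For each mirror, one of the following holds.*

(i) *Every integral lift of $r$ is admissible.*

(ii) *There is an admissible $\phi$ with $\phi^2=1$, and $u\phi$ is admissible exactly when $u\equiv1\pmod{\mathfrak p(c,r)}$.*

*Case (ii) occurs exactly when $(c,r)$ is conjugate to a glued pair. We then call the mirror glued.*

*Proof.* The first assertion is clear for conjugation by units. For $\psi_n$ with $n\ne r$, apply both parts of Lemma 7.1. For $n=r$, use Proposition 6.2 and the identity $\psi_n(u\psi_n)\psi_n=n(u)\psi_n$. Every mirror is conjugate to one with $r$ simple, so the rest follows from Proposition 6.2. ∎

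**Proposition 7.4.** *There is a homomorphic section $\kappa:W_0\to\tilde W$ such that $\kappa(r)$ is admissible for every mirror $(c,r)$.*

*Proof.* Fix $c\in\Gamma_0$, with stabilizer $W_c\subset W_0$. Take the preimage of $W_c$ in $\tilde W$, and divide by the units $u$ with $u_c(0)=1$. The result is a central extension $\tilde W_c$ of $W_c$ by $\mathbb C^\times$.

*Step 1: the glued reflections.* Let $W'\subset W_c$ be generated by the reflections $r$ for which $(c,r)$ is glued. This set of reflections is stable under conjugation by $W_c$. So $W'$ is normal, and these are all of its reflections.

By Lemma 7.3, the admissible lifts of such an $r$ define a single involution $\tilde r\in\tilde W_c$. The map $r\mapsto\tilde r$ commutes with conjugation. Each braid relation says that one reflection is a specified conjugate of another, so the $\tilde r$ satisfy the braid relations. They therefore generate a normal subgroup $\tilde W'$ that maps isomorphically onto $W'$.

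*Step 2: the complement.* Write $W_c=W'\rtimes\mathcal R$, where $\mathcal R$ is the stabilizer of a chamber of $W'$. The group $\mathcal R$ fixes a real vector $v$ in that open chamber. Replacing $(c,v)$ by a conjugate, we may assume that $v$ is dominant. Its stabilizer $W_v\subset W_0$ contains $\mathcal R$ and is generated by simple reflections $n_1,\dots,n_k$.

No reflection $r\in W_v$ forms a glued mirror with $c$. So each pair $(c,r)$ is conjugate to a split pair. By Lemma 6.1(a) and Lemma 3.1(e), $r$ is the reflection in a noncompact imaginary root of $\mathsf T$.

Conversely, every imaginary root that vanishes on $v$ gives a reflection in $W_v$. So all these roots are noncompact. If two nonproportional ones were not orthogonal, their sum or difference would be a compact imaginary root vanishing on $v$. Hence $W_v\cong(\mathbb Z/2)^k$, and its only reflections are the $n_i$.

Let $J_i$ be the set of simple roots attached to $n_i$. Let $J_i^\circ$ be the union of the connected components of $J_i$ that are not contained in $I$. The roots in $\Phi_{J_i}\setminus\Phi_I$ span the same space as $J_i^\circ$, and they restrict to nonzero multiples of $t_{n_i}$.

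Suppose two such roots, for different $i$, were not orthogonal. Their sum or difference would then give a further reflecting hyperplane through $v$. So the $J_i^\circ$ are mutually orthogonal. Since $y_{n_i}\in W_{J_i^\circ}$, the element $y=\prod y_{n_i}$ satisfies $B_y\cong\prod B_{y_{n_i}}$, with the factors in any order.

All pairs $(c',n_i)$ with $c'\in cW_v$ are split. So Lemma 6.1(b) gives isomorphisms $(c'n_i)B_y\to c'B_y$ of degree $n_i$. Composing them, we obtain for each $a\in\mathcal R$ an automorphism $u_a$ of $P_cB_y$ of degree $a$.

*Step 3: $cB_y$ has an indecomposable summand of multiplicity one.* By (V3) it is enough to see this in $\mathcal E$. The parabolic defined by $v$ is $\vartheta$-stable, and $\vartheta$ preserves the factor of type $J_i^\circ$ in its adjoint Levi quotient. The type of a simple root in $J_i^\circ$ can be read off in that factor.

Concatenate the chosen reduced words for the $y_{n_i}$. Each letter is then a complex ascent or is noncompact imaginary, so it raises the dimension of the orbit by one. The corresponding Bott–Samelson variety over $O$ therefore maps generically finitely to the closure of an orbit $O_y$. The preimage of $O_y$ is a single $\mathsf K$-orbit, because $\mathsf K$ permutes the irreducible components of the source transitively.

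On $O_y$, the direct image of the local system is thus induced from a character of a subgroup of finite index in the stabilizer. The component group of the stabilizer is abelian, so the induced representation is multiplicity free. The summands of the Bott–Samelson bimodule other than $B_y$ have smaller length, so they contribute nothing on $O_y$. This proves the claim.

*Step 4: lifts of $\mathcal R$ commute.* By Step 3, both $\mathrm{End}(P_cB_y)$ and $\mathrm{End}(E_cB_y)$ have a homomorphism to $\mathbb C$. On their common local subring of elements of degree $e$, it is the residue map. So in either ring, a commutator of homogeneous units with degrees in $\mathcal R$ has degree $e$ and residue $1$.

Let $\phi_a$ and $\phi_b$ be integral lifts of $a,b\in\mathcal R$. By the definition of the product of lifts, $\phi_a(u_a)$ is a unit with inverse $(\phi_a^{-1})(u_a^{-1})$, where $\phi_a^{-1}$ is the inverse in $\tilde W$. Similarly,
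$$[\phi_a,\phi_b]\cdot[u_a,u_b]=[\phi_a(u_a),\phi_b(u_b)],\qquad\text{with }[\phi_a,\phi_b]\in\mathbf S^\times.$$
Taking residues shows that $\phi_a$ and $\phi_b$ commute in $\tilde W_c$.

So $\tilde W_c/\tilde W'$ is an abelian extension of $\mathcal R$ by the divisible group $\mathbb C^\times$, and it splits. We obtain a section $W_c\to\tilde W_c$ that sends each glued reflection $r$ to $\tilde r$.

*Step 5: extension to $W_0$.* Write $\mathbf S^\times=(\mathbb C^\times)^{\Gamma_0}\times\mathbf U$, where $\mathbf U=1+\mathrm{rad}\,\mathbf S$. The first factor is coinduced from $W_c$. By Shapiro's lemma for $H^2$ and $H^1$, our section comes from a section $W_0\to\tilde W/\mathbf U$. Since $\mathbf U$ is a $\mathbb Q$-vector space, this lifts to a section $\kappa:W_0\to\tilde W$.

Let $(c,r)$ be glued, and write $\kappa(r)=u\phi$ with $\phi$ as in Lemma 7.3(ii). Then $u_c(0)=1$ and $u\,r(u)=1$. Modulo $\mathfrak p(c,r)$ this gives $u^2=1$, hence $u=1$. So $\kappa(r)$ is admissible. Conjugating by the $\kappa(w)$ treats the other elements of $\Gamma_0$. ∎

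**Corollary 7.5.** *There is an equivalence $\mathcal P\simeq\mathcal E$ of $\mathbb S$-module categories with $P_c\mapsto E_c$ for all $c\in\Gamma_0$.*

*Proof.* The $\mathbf S$-modules $H(B)$ and $H'(B)$ are projective, so each is the intersection of its localizations at primes of height one. It suffices to show that the family $(\kappa(w))_{w\in W_0}$ is good at every $\mathfrak p$.

In degree $w$, the ring $\mathbf S$ acts on the right through $w:\mathbf S\to\mathbf S_{\mathfrak p}$. Two of these homomorphisms agree modulo $\mathfrak p$ only if $\mathfrak p=\mathfrak p(c,r)$ and the degrees are $w$ and $rw$. By the Chinese remainder theorem, $H_{\mathfrak p}$ is the direct sum of the $H_{\mathfrak p}^{\{w,rw\}}$ when $\mathfrak p=\mathfrak p(c,r)$. For any other $\mathfrak p$ it is the direct sum of the $H^w_{\mathfrak p}$. The same holds for $H'$.

In the second case, integrality of the $\kappa(w)$ suffices. In the first case, take $w$ shorter than $rw$ in $W_0$. A reduced word for $w$ does not cross the hyperplane of $r$. Starting from the good family $(1,\kappa(r))$, repeated use of Lemma 7.1(a) shows that $(\kappa(w),\kappa(rw))$ is good. ∎

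## 8. Matching the simple objects

The equivalence sends $P_\gamma$ to $E_{\pi\gamma}$, for some permutation $\pi$ of $\Gamma$. This permutation fixes $\Gamma_0$, and by (V3) it preserves all multiplicities in the objects $E_\gamma B$. We now correct the equivalence so that $\pi$ becomes the identity.

By induction along arrows, the support of $E_{\pi\gamma}$ lies in that of $E_\gamma$. Since $\pi$ has finite order, it preserves orbits. It therefore preserves arrows and descents, and by (L3) it commutes with the cross action.

Every parameter off the open orbit is the source of an arrow. So we can choose $\delta\in\Gamma$ on the open orbit. Put $\mathcal N=\mathcal L_{\pi\delta}\otimes\mathcal L_\delta^{-1}$.

Each orbit of codimension one is met transversally by a fibre of some $p_s$. If $s$ is complex for $\delta$, both local systems have trivial monodromy around that orbit. If $s$ is real, the monodromy is $1$ or $-1$ according as $s$ is a descent or not. So $\mathcal N$ has trivial monodromy around every boundary divisor, and it extends to $X$.

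Since $X$ is simply connected, $\mathcal N$ comes from a character of $\pi_0(\mathsf K)$. Tensoring with $\mathcal N^{-1}$ is an $\mathbb S$-linear autoequivalence. It takes $E_{\pi\delta}$ to $E_\delta$, so it preserves our summand of $\mathcal E$. After composing with it, we may assume that $\pi\delta=\delta$. The new $\pi$ still preserves orbits, arrows and the cross action.

The set $\Gamma$ is a connected component of the graph of arrows, that is, a block in Vogan's sense. The parameters of a block that lie on the open orbit are related by the cross action [Vo, Theorems 8.5 and 8.8]. So $\pi$ fixes all of them.

By (L2), the source of an $s$-arrow is determined by its orbit and the target. Descending induction on $d$ now gives $\pi=\mathrm{id}$. This proves the theorem for regular $\chi$.

## 9. Singular infinitesimal character

Let $\chi_0$ be singular, represented by $\lambda_0$. Choose a regular $\lambda$ that differs from $\lambda_0$ by an algebraic character of the Cartan subgroup, such that $\lambda_0$ is nonnegative on $\Phi^+$. Let $R_0\subset R$ be the ring of invariants of the stabilizer of $\lambda_0$. Define $\mathcal P_0$ and $\mathcal E_0$ for $\chi_0$ as in §2.

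The parameter stack for $\chi_0$ is the union of the stacks $X_0/\mathsf K$, for the same groups $\mathsf K$. Here $p:X\to X_0$ is the projection to the partial flag variety defined by the singular roots.

On each side we have a biadjoint pair of functors $T_{\rm off}$ and $T_{\rm on}$. They are translation off and onto the walls for representations, and $p^*$ and $p_*$ for sheaves. They extend to exact functors between the abelian categories of finitely generated modules.

The Langlands correspondence is compatible with them [ABV, Proposition 16.6]. Namely, $T_{\rm on}L_\gamma=L_{\gamma_0}$ if $E_\gamma$ is a shift of $p^*E_{\gamma_0}$, and $T_{\rm on}L_\gamma=0$ if $E_\gamma$ is not a pullback. By adjunction, the simple $\mathcal E$-modules obey the same rule.

On each side the identity is a summand of $T_{\rm on}T_{\rm off}$, so $T_{\rm off}$ is faithful. By Beck's theorem, the singular category is the category of comodules over $T_{\rm off}T_{\rm on}$ in the regular category. This comonad is the action of a coalgebra in $\mathbb S$ whose underlying object is $R\otimes_{R_0}R$. For representations this follows from [BG], and for sheaves it follows from base change.

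Any two coalgebra structures on $R\otimes_{R_0}R$ are isomorphic. To see this, note that a comultiplication is determined by the image $u\in R\otimes_{R_0}R\otimes_{R_0}R$ of $1\otimes1$. This ring is local, so the counit axiom forces $u$ to be a unit. Coassociativity says that $u$ is a multiplicative Amitsur 2-cocycle. After scaling $u$ to have constant term $1$, its logarithm is an additive Amitsur cocycle. That is a coboundary, because $R$ is faithfully flat over $R_0$. Exponentiating shows that $u$ is a coboundary, so the coalgebra is the standard one.

The $\mathbb S$-linear equivalence of §8 therefore induces an equivalence of the singular categories that commutes with $T_{\rm off}$. It also commutes with the right adjoint $T_{\rm on}$, so it matches the simple objects as required. Restricting to objects of finite length completes the proof of the theorem. ∎

## References

- [ABV] J. Adams, D. Barbasch, D. Vogan, *The Langlands Classification and Irreducible Characters for Real Reductive Groups*, Progr. Math. 104, Birkhäuser, 1992.
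- [AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a p-th root of unity and of semisimple groups in characteristic p: independence of p*, Astérisque 220 (1994).
- [BG] J. Bernstein, S. Gelfand, *Tensor products of finite and infinite dimensional representations of semisimple Lie algebras*, Compositio Math. 41 (1980).
- [BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).
- [Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- [BV] R. Bezrukavnikov, K. Vilonen, *Koszul duality for quasi-split real groups*, Invent. Math. 226 (2021); arXiv:1510.08343.
- [F] P. Fiebig, *The combinatorics of category O over symmetrizable Kac–Moody algebras*, Transform. Groups 11 (2006).
- [IY] A. Ionov, Z. Yun, *Tilting sheaves for real groups and Koszul duality*, arXiv:2301.05409.
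- [Kn] A. Knapp, *Commutativity of intertwining operators for semisimple groups*, Compositio Math. 46 (1982).
- [KS] A. Knapp, E. Stein, *Intertwining operators for semisimple groups II*, Invent. Math. 60 (1980).
- [KV] A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton University Press, 1995.
- [LV] G. Lusztig, D. Vogan, *Singularities of closures of K-orbits on flag manifolds*, Invent. Math. 71 (1983).
- [LW] N. Libedinsky, G. Williamson, *The anti-spherical category*, Adv. Math. 405 (2022).
- [S1] W. Soergel, *Kategorie O, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).
- [S2] W. Soergel, *The combinatorics of Harish-Chandra bimodules*, J. Reine Angew. Math. 429 (1992).
- [S3] W. Soergel, *Langlands' philosophy and Koszul duality*, in *Algebra – Representation Theory* (Constanta, 2000), Kluwer, 2001.
- [SV] B. Speh, D. Vogan, *Reducibility of generalized principal series representations*, Acta Math. 145 (1980).
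- [SVW] W. Soergel, R. Virk, M. Wendt, *Equivariant motives and geometric representation theory*, with an appendix by F. Hörmann and M. Wendt, arXiv:1809.05480.
- [Vo] D. Vogan, *Irreducible characters of semisimple Lie groups IV. Character-multiplicity duality*, Duke Math. J. 49 (1982).
- [Vu] T. Vu, *On the functor relating Harish-Chandra bimodules and Soergel bimodules*, arXiv:2507.17067.
- [Wa] N. Wallach, *Real Reductive Groups I*, Academic Press, 1988.
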